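\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand\PP{\mathbb P}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\HH{\mathbb H}
\newcommand\cO{\mathcal O}
\newcommand\cC{\mathcal C}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\supp{\operatorname{supp}}
\newcommand\pos[1]{\langle #1\rangle}
\newcommand\wh{\widehat}
\newcommand\wt{\widetilde}

\numberwithin{equation}{section}
\newtheorem{defn}[equation]{Definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\title[Convexity of cscK classes]{Convexity of constant scalar curvature classes on minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that on a minimal surface of general type the K\"ahler classes containing constant scalar curvature metrics form, after an explicit change of variable, a convex subset of hyperbolic space. In particular they form a contractible cone, preserved by adding multiples of the canonical class. The latter property fails for threefolds. We also give a smooth quintic surface which is slope stable for every polarisation but K-unstable for some, answering a question of Stoppa and Tenni.
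\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth projective surface over $\C$ whose canonical class $K$ is nef and not numerically trivial. The main case is that of a minimal surface of general type. A K\"ahler class $\alpha\in H^{1,1}(X,\R)$ has slope
\[\mu(X,\alpha)=-\frac{K\cdot\alpha}{\alpha^2}<0,\]
and we call it a \emph{cscK class} if it contains a K\"ahler metric of constant scalar curvature.

K\"ahler classes near $K$ are cscK. More precisely, by the work of X. X. Chen \cite{chen} and Song--Weinkove \cite{sw} on the $J$-equation and the existence theorem of Chen--Cheng \cite{cc}, if $K$ is ample and the class
\begin{equation}\label{theta}
\theta(\alpha)=2\,\frac{K\cdot\alpha}{\alpha^2}\,\alpha-K
\end{equation}
is K\"ahler, then $\alpha$ is cscK. See \cite{sd_opt}, \cite{ksd} for refinements and for the shape of the region where the $J$-equation is solvable. Far from $K$ there are obstructions. The slope instability of Ross and Thomas \cite{rt_diff} was used by Ross \cite{ross}, Panov--Ross \cite{pr} and Stoppa--Tenni \cite{st} to find classes which are not cscK on manifolds of general type.

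It is now known that a class is cscK if and only if it is uniformly K-stable \cite{bj_ytd}, \cite{mpwn}, \cite{tru1}, \cite{tru2}. This is a statement about one class at a time, and it does not say whether the set of cscK classes is even connected. Our main result produces new cscK classes from known ones.

\begin{thm}\label{main}
Let $\alpha_1,\dots,\alpha_r$ be cscK classes on $X$ and let $a_i\geq0$ satisfy $\sum a_i\leq1$. If $\alpha$ is a K\"ahler class such that
\[\theta(\alpha)-\sum a_i\,\theta(\alpha_i)\]
is nef, then $\alpha$ is a cscK class.
\end{thm}

The case $r=0$ contains the criterion recalled above. The meaning of the general case comes from the identity $\theta(\alpha)^2=K^2$. When $K^2>0$ the map $\theta$ embeds the set of K\"ahler rays in the hyperbolic space
\[\HH=\{\theta\in H^{1,1}(X,\R):\theta^2=K^2,\ \theta\cdot K>0\}.\]
Its inverse sends $\theta$ to the ray through $\theta+K$.

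\begin{cor}\label{cor}
Let $X$ be a minimal surface of general type.
\begin{enumerate}
\item[(i)] The image under $\theta$ of the set of cscK classes is a nonempty, open, geodesically convex subset of $\HH$. In particular the set of cscK classes is contractible.
\item[(ii)] If $\alpha$ is cscK then so is $\alpha+tK$ for all $t\geq0$. If $K$ is ample, every cscK metric is joined to the K\"ahler--Einstein metric by a smooth path of cscK metrics.
\item[(iii)] There is a set of pairs $(\gamma,c)$ depending only on $X$, with $\gamma\neq0$ a pseudoeffective class and $c\geq0$, such that a K\"ahler class $\alpha$ is cscK if and only if, for all these pairs,
\[\mu(X,\alpha)<\frac{c-K\cdot\gamma}{2\,\alpha\cdot\gamma}.\]
\end{enumerate}
\end{cor}

Part (ii) says that existence of a cscK metric persists along the classes of the K\"ahler--Ricci flow. By part (iii) it is governed by inequalities of the same linear shape as those for the $J$-equation, although we do not determine the pairs $(\gamma,c)$.

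For the proof we write the valuative form of K-stability as an integral over a convex family of divisors. Given a family which destabilises a class, we must move it in two opposite directions without increasing the average of this integral. Keeping the divisors fixed does not work, because rational curves entering the Zariski decomposition can contribute with the wrong sign. We discretise the problem and take an optimal family. Optimality controls these curves, and the family can then be moved by a sequence of orthogonal projections.\\

Stoppa and Tenni \cite{st} asked for a polarised manifold of general type which is slope stable but K-unstable. Panov and Ross \cite{pr} had found a rational surface which is slope stable but not K-stable. In the last section we show that on a surface of general type slope stability can miss the boundary of the cscK region entirely.

\begin{thm}\label{quintic}
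A very general quintic surface in $\PP^3$ containing a cuspidal plane cubic is smooth, is slope stable with respect to every polarisation, and has K-unstable polarisations.
\end{thm}

We end with a threefold with ample canonical bundle for which the first assertion of Corollary \ref{cor}(ii) is false.\\

\noindent\textbf{Notation.} A model is a birational morphism $\pi\colon Y\to X$ with $Y$ a smooth projective surface. We omit pullbacks, so $K$ always means $\pi^*K_X$. Curves are reduced and irreducible, and $A(C)\geq1$ is the log discrepancy over $X$ of a curve $C\subset Y$. Divisors have real coefficients and are compared coefficientwise. We write $\cP$ for the cone of $(1,1)$-classes with positive square and positive degree, and $\overline\cP$ for its closure. If $\xi$ is big, $\pos\xi$ is the positive part of its Zariski decomposition \cite{bou}; otherwise $\pos\xi=0$. The negative part of a big class $\xi$ is the least effective divisor $N$ with $\xi-N$ nef. Finally we set $\wh\xi=2\xi-K$.

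\section{Main result}
We normalise a K\"ahler class by setting $\Lambda(\alpha)=-\mu(X,\alpha)\alpha$, so that $\theta(\alpha)=\wh{\Lambda(\alpha)}$. Normalised classes are those with $\Lambda^2=K\cdot\Lambda$. We work on the larger set
\[\Omega=\{\Lambda\text{ K\"ahler}:\Lambda^2\geq K\cdot\Lambda\}=\{\Lambda\text{ K\"ahler}:\wh\Lambda\in\overline\cP,\ \wh\Lambda^2\geq K^2\},\]
which is convex by the Hodge index theorem.

Fix $\kappa>0$. For an effective divisor $B$ on a model put $E(B)=\sum_{C\subset\supp B}A(C)\,C$. For $\Lambda\in\Omega$ and $P=\pos{\Lambda-B}$ put
\begin{align}
h_\kappa(\Lambda,B)&=\kappa E(B)\cdot P+K\cdot P-P^2+\Lambda^2-K\cdot\Lambda\label{h}\\
&=\kappa E(B)\cdot P+\tfrac14\big(\wh\Lambda^2-\wh P^2\big).\nonumber
\end{align}

\begin{defn}
A \emph{system} is a family $B_\lambda=\sum b_C(\lambda)C$, $\lambda\in[0,T]$, supported on finitely many curves of a model, where each $b_C\geq0$ is continuous and convex with $b_C(0)=0$. We denote by $\cS_\kappa$ the set of $\Lambda\in\Omega$ such that for all systems
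\[\int_0^Th_\kappa(\Lambda,B_\lambda)\,d\lambda\geq0.\]
\end{defn}

The sets $\cS_\kappa$ increase with $\kappa$. To relate them to cscK metrics we recall the valuative criterion. It is due to Boucksom--Jonsson \cite{bj_div} for ample classes, building on \cite{dl}, and to Mesquita-Piccione--Witt Nystr\"om \cite{mpwn} for K\"ahler classes.

Let $v_0$ be the trivial valuation, and let $v_i=c_i\operatorname{ord}_{C_i}$, $1\leq i\leq m$, be distinct valuations given by curves on a model and $c_i\in\Q_{>0}$. For $t\in\R^{m+1}$ let $B_\lambda$ be the divisor imposing the conditions $v_i\geq\lambda-t_i$. That is, $B_\lambda$ is the least effective divisor whose coefficient along $C_i$ is at least $(\lambda-t_i)/c_i$ for all $i\geq1$. The energy of the largest non-Archimedean potential $\varphi$ with $\varphi(v_i)\leq t_i$ for all $i\geq0$ is the concave function of $t$
\[f_\alpha(t)=t_0-\int_{-\infty}^{t_0}\Big(1-\frac{\pos{\alpha-B_\lambda}^2}{\alpha^2}\Big)d\lambda.\]
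See \cite{bj_div}, \cite{dxz}, \cite{mpwn}; the last reference displays the formula for the valuations $\operatorname{ord}_{C_i}$, and we have recorded the scalings $c_i$ and the cutoff imposed by $v_0$. A probability measure $\nu=\sum\xi_i\delta_{v_i}$ is called divisorial. Its energy
\[\|\nu\|_\alpha=\max_t\big(f_\alpha(t)-\xi\cdot t\big)\]
is differentiable in $\alpha$, and one sets
\[\beta_\alpha(\nu)=\sum_{i\geq1}\xi_ic_iA(C_i)+\frac{d}{ds}\Big|_{s=0}\|\nu\|_{\alpha+sK}.\]
This is the non-Archimedean Mabuchi invariant of the potential with Monge--Amp\`ere measure $\nu$.

\begin{thm}[\cite{mpwn}, \cite{tru2}]\label{ytd}
A K\"ahler class $\alpha$ on $X$ is cscK if and only if there is $\delta>0$ such that $\beta_\alpha(\nu)\geq\delta\|\nu\|_\alpha$ for all divisorial measures $\nu$.
\end{thm}

Indeed by \cite{mpwn} this condition is equivalent to uniform K-stability for models, and it implies existence. Conversely, $X$ is not uniruled, so a cscK metric is unique in its class \cite{bb}. The class is then uniformly K-stable \cite{dr}, \cite{sd_k}, and hence uniformly K-stable for models \cite{tru2}. The rest of the proof of Theorem \ref{main} is intersection theory on surfaces.

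\begin{lem}\label{cone}
Let $\Lambda$ be normalised and suppose that $P$ and $\Lambda-P$ lie in $\overline\cP$. Then $K\cdot P\geq P^2$.
\end{lem}
\begin{proof}
Write $K=\Lambda+k$ and $P=p\Lambda+q$ with $k,q\in\Lambda^\perp$, and give $\Lambda^\perp$ the Euclidean norm $|x|^2=-x^2/\Lambda^2$. Then $|k|\leq1$ and $|q|\leq\min(p,1-p)$, so
\[(K\cdot P-P^2)/\Lambda^2\geq p-|q|-p^2+|q|^2=(p-|q|)(1-p-|q|)\geq0.\qedhere\]
\end{proof}

\begin{prop}\label{criterion}
A K\"ahler class $\alpha$ is cscK if and only if $\Lambda(\alpha)\in\cS_\kappa$ for some $\kappa<1$.
\end{prop}
\begin{proof}
Let $\Lambda=\Lambda(\alpha)$ and $P_\lambda=\pos{\Lambda-B_\lambda}$. By convexity of $B_\lambda$, the class $\Lambda-B_\lambda$ lies on the boundary of the big cone for at most one $\lambda$. The volume $\pos\xi^2$ is locally Lipschitz, and off this boundary it has the continuous gradient $2\pos\xi$. So $f$ is $C^1$ and we may differentiate under the integral.

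A point $t$ computes $\|\nu\|_\Lambda$ exactly when $\xi=\nabla_tf_\Lambda(t)$, and every $t$ arises in this way from some $\nu$. At such a point the derivatives of $\|\nu\|$ and of $f$ with respect to the class agree. Since $\Lambda^2=K\cdot\Lambda$ we find
\begin{equation}\label{beta}
\beta_\Lambda(\nu)=\frac2{\Lambda^2}\int_{-\infty}^{t_0}h_1(\Lambda,B_\lambda)\,d\lambda,\qquad
\|\nu\|_\Lambda=\frac2{\Lambda^2}\int_{-\infty}^{t_0}B_\lambda\cdot P_\lambda\,d\lambda.
\end{equation}
For the second formula we used Euler's identity, as $f$ is homogeneous of degree one in $(\Lambda,t)$, together with $(\Lambda-P_\lambda)\cdot P_\lambda=B_\lambda\cdot P_\lambda$.

Up to translating $\lambda$, the families which occur here are the piecewise linear systems with rational slopes. Any system is a uniform limit of these, with the same support at each $\lambda$. So by Theorem \ref{ytd} and dominated convergence, $\alpha$ is cscK if and only if for some $\delta>0$ and all systems
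\begin{equation}\label{uniform}
\int h_1(\Lambda,B_\lambda)\,d\lambda\geq\delta\int B_\lambda\cdot P_\lambda\,d\lambda.
\end{equation}

We claim that there is $c>0$, depending only on $(X,\Lambda)$, such that for all effective $B$ and $P=\pos{\Lambda-B}$,
\begin{equation}\label{bounds}
B\cdot P\leq c\,E(B)\cdot P,\qquad K\cdot P-P^2\geq-c\,B\cdot P.
\end{equation}
We may assume that $\Lambda-B$ is big. Choose an ample class $L$ with $L-\Lambda$ K\"ahler. Positivity of the global log canonical threshold of $L$ bounds the coefficient of $B$ along any curve $C$ by $cA(C)$. This gives the first inequality. For the second, consider the effective class $D=\Lambda-P$. If $D^2\geq0$ we apply Lemma \ref{cone}. If $D^2<0$, and $c$ is so large that $c\Lambda-K$ is nef, then
\[K\cdot P-P^2=(2\Lambda-K)\cdot D-D^2\geq-c\,\Lambda\cdot D\geq-c\,P\cdot D=-c\,B\cdot P.\]

By \eqref{bounds}, for $\kappa<1$ we have
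\[h_1\geq h_\kappa+\frac{1-\kappa}{c}\,B\cdot P,\qquad h_\kappa\geq\kappa h_1-(1-\kappa)c\,B\cdot P.\]
The first inequality shows that $\Lambda\in\cS_\kappa$ implies \eqref{uniform}. The second gives the converse for $\kappa$ close to $1$.
\end{proof}

From now on $\kappa>0$ is fixed and we write $h=h_\kappa$. We first study the effect of adding a nef class.

\begin{prop}\label{nef}
Let $\Lambda,\Lambda'\in\Omega$ satisfy $\wh{\Lambda'}=a\wh\Lambda+2H$ with $0\leq a\leq1$ and $H$ nef. If $\Lambda\in\cS_\kappa$, or if $a=0$, then $\Lambda'\in\cS_\kappa$.
\end{prop}
\begin{proof}
We have $\Lambda'=a\Lambda+H'$, where $H'=H+\frac{1-a}2K$ is nef. Let $B$ be effective and $P'=\pos{\Lambda'-B}$.

Suppose first that $a\Lambda-B$ is big, so that $a>0$, and let $P=\pos{\Lambda-B/a}$. Adding a nef class can only decrease the negative part. Hence $P'=aP+H'+N$ with $N\geq0$ and $P\cdot N=0$, and in particular $N^2\leq0$. Every curve $C$ satisfies $P'\cdot C\geq aP\cdot C$: if $C\subset\supp N$ the right hand side vanishes, and otherwise $(H'+N)\cdot C\geq0$. Moreover $\wh{P'}=a\wh P+2H+2N$, and expanding gives
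\[\tfrac14\big(\wh{\Lambda'}^2-\wh{P'}^2\big)-\tfrac{a^2}4\big(\wh\Lambda^2-\wh P^2\big)=2(\Lambda'-P')\cdot H+aK\cdot N-N^2\geq0.\]
Therefore
\begin{equation}\label{level}
h(\Lambda',B)\geq a^2h(\Lambda,B/a).
\end{equation}

Next we show that $h(\Lambda',B)<0$ forces $a\Lambda-B$ to be big. By \eqref{h} it gives $P'^2>K\cdot P'$ and $\wh{P'}^2>\wh{\Lambda'}^2\geq0$. Thus $\Lambda'-B$ is big and $\wh{P'}\cdot P'>0$, so $\wh{P'}\in\cP$. As $\Lambda'-P'$ is effective, for $0\leq s\leq1$ we have
\[(\wh{P'}-2sH)^2>(\wh{\Lambda'}-2sH)^2=\big(a\wh\Lambda+2(1-s)H\big)^2\geq0.\]
By continuity $\wh{P'}-2H\in\cP$. So $2(P'-H')=\wh{P'}-2H+aK$ is big. The class $a\Lambda-B$ is the sum of $P'-H'$ and an effective divisor, so it is big too.

Now take a system. The values of $\lambda$ for which $a\Lambda-B_\lambda$ is big form an initial interval, which is empty if $a=0$. The integral of $h(\Lambda',B_\lambda)$ over this interval is nonnegative by \eqref{level}. Outside it the integrand is nonnegative.
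\end{proof}

We need two standard facts behind the Zariski decomposition (compare \cite{bauer}). Let $T$ be a finite set of curves with negative definite intersection matrix.
\begin{enumerate}
\item[(Z1)] If a divisor $\Sigma$ has nonnegative coefficients outside $T$, and $\Sigma\cdot C\leq0$ for all $C\in T$, then $\Sigma\geq0$.
\item[(Z2)] For every class $\xi$ there is a least effective divisor $N=N_T(\xi)$ supported on $T$ such that $(\xi-N)\cdot C\geq0$ for all $C\in T$. Equality holds for $C\subset\supp N$.
\end{enumerate}

The following is the main step.

\begin{prop}\label{convex}
The set $\cS_\kappa$ is convex.
\end{prop}

We prove it by passing to a discrete problem. Fix a finite set $\cC$ of curves on a model. An effective divisor $D$ supported on $\cC$ is \emph{admissible} for $\Lambda\in\Omega$ if $P=\Lambda-D$ lies in $\overline\cP$ and $P\cdot C\geq0$ for all $C\in\cC$. For such $D$ put
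\[g(\Lambda,D)=\big(K+\kappa E(D)\big)\cdot P-P^2+\Lambda^2-K\cdot\Lambda.\]
A \emph{chain} of length $l\geq0$ is a sequence of admissible divisors $D_0=0,D_1,\dots,D_l$ with $D_{k-1}+D_{k+1}\geq2D_k$ for $0<k<l$. It is then nondecreasing. We write $D_k=\sum d_{k,C}\,C$ and $P_k=\Lambda-D_k$, and set
\[m_n(\Lambda)=\min\sum_{k=1}^lg(\Lambda,D_k),\]
the minimum being over all chains of length $l\leq n$. Note that $m_n\leq0$.

As $\Lambda$ varies in a compact set, the admissible pairs $(\Lambda,D)$ form a compact set. The function $g$ is lower semicontinuous on it, because $P\cdot C\geq0$ for $C\in\cC$. So the minimum is attained, and $m_n$ is lower semicontinuous.

\begin{lem}\label{key}
Let $\Lambda$ be an interior point of a segment in $\Omega$ with direction $\eta$. Then for all sufficiently small $\epsilon>0$,
\[m_n(\Lambda+\epsilon\eta)+m_n(\Lambda-\epsilon\eta)\leq2m_n(\Lambda).\]
\end{lem}
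\begin{proof}
Among the chains computing $m_n(\Lambda)$ choose one of least length $l$. If $l=0$ there is nothing to prove. Otherwise $g(\Lambda,D_l)<0$, which forces $P_l^2>0$. As $P_k^2-P_l^2=(P_k+P_l)\cdot(D_l-D_k)\geq0$, all $P_k$ lie in $\cP$. By the Hodge index theorem the sets
\[Z_k=\{C\in\cC:P_k\cdot C=0\}\]
are negative definite.

We will twice use the following remark, which applies to any sequence of admissible divisors with $D_0=0$ and all $P_k\in\cP$.
\begin{enumerate}
\item[$(*)$] The sequence is a chain provided $d_{k-1,C}+d_{k+1,C}\geq2d_{k,C}$ whenever $0<k<l$, $d_{k,C}>0$ and $P_k\cdot C>0$.
\end{enumerate}
Indeed $\Sigma=D_{k-1}+D_{k+1}-2D_k$ then has nonnegative coefficients outside $Z_k$, while $\Sigma\cdot C=-(P_{k-1}+P_{k+1})\cdot C\leq0$ for $C\in Z_k$. So (Z1) applies.

Put $W_k=\kappa E(D_k)$, $G_k=K+W_k$ and $R_k=N_{Z_k}(G_k)$. Since $K$ is nef, minimality in (Z2) gives $R_k\leq W_k|_{Z_k}$. Let
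\[U_k=\{C\in\cC:d_{k,C}>0,\text{ and }d_{j,C}\,(P_j\cdot C)=0\text{ for all }j\leq k\}\subset Z_k.\]
These are the curves on which $P_j$ has had degree zero ever since they entered the support.

\smallskip
\emph{Step 1: $R_k$ is supported on $U_k$.} Let $T$ be the set of components of $R_k$. We write a superscript $\circ$ for the part of a divisor outside $T$. For $j<k$ replace $D_j$ by
\[D_j'=D_j^\circ+N_T(\Lambda-D_j^\circ).\]
By (Z2) the divisor $\Delta=D_j-D_j'$ is effective and supported on $T$. So $P_j'=P_j+\Delta$ is nonnegative on $\cC$, and
\[P_j'^2-P_j^2=2P_j'\cdot\Delta-\Delta^2\geq0,\]
with equality only if $\Delta=0$. In particular $D_j'$ is admissible. By (Z2) again,
\begin{equation}\label{slack}
d'_{j,C}\,(P_j'\cdot C)=0\quad\text{for }C\in T.
\end{equation}
Also $T\subset Z_k$, and the coefficients outside $T$ are unchanged. Hence $(*)$ shows that $D_0',\dots,D'_{k-1},D_k,\dots,D_l$ is a chain.

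We now compare the linear terms of $g$. Let $V=W_k|_T-R_k$, so that $0\leq V\leq W_k|_T$. The class $G_k-R_k=K+W_k^\circ+V$ is orthogonal to $T$. Therefore
\[(K+W_j^\circ)\cdot\Delta\leq(K+W_k^\circ)\cdot\Delta=-V\cdot\Delta\leq W_j|_T\cdot P_j.\]
For the last inequality note that $-C\cdot\Delta\leq C\cdot P_j$ for all $C\in T$, and that $-C\cdot\Delta\leq0$ if $d_{j,C}=0$. Together with \eqref{slack} this gives
\[\big(K+\kappa E(D_j')\big)\cdot P_j'=(K+W_j^\circ)\cdot(P_j+\Delta)\leq G_j\cdot P_j.\]
So $g(\Lambda,D_j')\leq g(\Lambda,D_j)$, with equality only if $\Delta=0$. Our chain is minimising, so $D_j'=D_j$ for all $j<k$. Since $T\subset Z_k$ and $T\subset\supp D_k$, \eqref{slack} now says that $T\subset U_k$.

\smallskip
\emph{Step 2: moving the chain.} Let $\eta_0=\eta$, and let $\eta_k$ be the orthogonal projection of $\eta_{k-1}$ to $U_k^\perp$. As $U_k$ is negative definite,
\begin{equation}\label{increase}
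\eta_k^2\geq\eta_{k-1}^2\geq\dots\geq\eta^2.
\end{equation}
Write $\eta_k=\eta-\rho_k$, where $\rho_0=0$ and $\rho_k-\rho_{k-1}$ is a divisor supported on $U_k$. Then $\supp\rho_k\subset\supp D_k$. For small $\epsilon$ of either sign put
\[N_k=N_{Z_k}(\epsilon\eta_k),\qquad\wt D_k=D_k+\epsilon\rho_k+N_k,\qquad\wt P_k=P_k+\epsilon\eta_k-N_k,\]
so that $\wt P_k=\Lambda+\epsilon\eta-\wt D_k$. Note that $N_k=O(\epsilon)$, and that $N_0=0$ because $\Lambda+\epsilon\eta$ is nef. The class $\wt P_k$ is nonnegative on $Z_k$, and zero on the components of $N_k$, by (Z2). For small $\epsilon$ it lies in $\cP$ and is positive on $\cC\setminus Z_k$. So $\wt D_k$ is admissible for $\Lambda+\epsilon\eta$. Moreover
\begin{equation}\label{orth}
\wt P_k\cdot C=N_k\cdot C=0\quad\text{for }C\in U_k.
\end{equation}
Indeed these two numbers have sum zero. The first vanishes if $C\subset\supp N_k$, and both are nonnegative otherwise.

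We check by $(*)$ that the $\wt D_k$ form a chain. Suppose $\wt d_{k,C}>0$ and $\wt P_k\cdot C>0$. Then $C\not\subset\supp N_k$, so $d_{k,C}>0$. By \eqref{orth} we have $C\notin U_k$, and then $C\notin U_{k+1}$ by the definition of these sets. Thus $\rho_{k-1}$, $\rho_k$ and $\rho_{k+1}$ have the same coefficient along $C$, and
\[\wt d_{k-1,C}+\wt d_{k+1,C}-2\wt d_{k,C}\geq d_{k-1,C}+d_{k+1,C}-2d_{k,C}\geq0.\]

\smallskip
\emph{Step 3: the estimate.} By Step 1 and \eqref{orth} we have $R_k\cdot N_k=0$. Hence
\[G_k\cdot N_k=(G_k-R_k)\cdot N_k\geq0.\]
The class $\wt P_k$ is orthogonal to each component of $N_k$. So $E(\wt D_k)\cdot\wt P_k=E(D_k)\cdot\wt P_k$ and $\wt P_k^2=(P_k+\epsilon\eta_k)^2-N_k^2\geq(P_k+\epsilon\eta_k)^2$. It follows that
\begin{multline*}
g(\Lambda+\epsilon\eta,\wt D_k)\leq G_k\cdot(P_k+\epsilon\eta_k)-(P_k+\epsilon\eta_k)^2\\
+(\Lambda+\epsilon\eta)^2-K\cdot(\Lambda+\epsilon\eta).
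\end{multline*}
The right hand side is a polynomial in $\epsilon$ of degree at most two. Its constant term is $g(\Lambda,D_k)$, and the coefficient of $\epsilon^2$ is $\eta^2-\eta_k^2\leq0$ by \eqref{increase}. Summing over $k$ and over the two signs of $\epsilon$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{convex}]
Let $\Lambda_0,\Lambda_1\in\cS_\kappa$. Suppose that some $\Lambda\in[\Lambda_0,\Lambda_1]$ has a system with $\int_0^Th(\Lambda,B_\lambda)\,d\lambda<0$. The integrand is nonnegative where $\Lambda-B_\lambda$ is not big, so after decreasing $T$ we may assume that $\Lambda-B_T$ is big.

Let $D(\lambda)$ be the least divisor with $D(\lambda)\geq B_\lambda$ and $\Lambda-D(\lambda)$ nef. Thus $\Lambda-D(\lambda)=\pos{\Lambda-B_\lambda}$. By minimality $D(\lambda)$ is convex and nondecreasing, and $D(0)=0$. Take $\cC$ to be the set of components of $D(T)$. Then the divisors $D(kT/n)$, $0\leq k\leq n$, form a chain. The function $g(\Lambda,D(\lambda))=h(\Lambda,B_\lambda)$ is piecewise continuous in $\lambda$, so taking Riemann sums shows that $m_n(\Lambda)\to-\infty$.

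On the other hand $m_n(\Lambda_i)$ is bounded below for $i=0,1$. To see this, note first that
\[h(\Lambda_i,D)\leq g(\Lambda_i,D)\]
for admissible $D$. Indeed if $P=\Lambda_i-D$ is big then $\pos P^2\geq P^2$, $K\cdot\pos P\leq K\cdot P$, and $\pos P\cdot C\leq P\cdot C$ for $C\in\cC$. If $P$ is not big then $P^2=0$ and the inequality is clear. Now interpolate a chain for $\Lambda_i$ linearly, to get a system of admissible divisors $D_s$, $s\in[0,l]$. For $s\in(k-1,k]$ the divisors $D_s$ and $D_k$ have the same support. Hence
\[|g(\Lambda_i,D_s)-g(\Lambda_i,D_k)|\leq c\sum_C(d_{k,C}-d_{k-1,C}),\]
where $c$ depends only on $\kappa$, $\cC$ and $\Lambda_i$. Therefore
\[0\leq\int_0^lh(\Lambda_i,D_s)\,ds\leq\sum_{k=1}^lg(\Lambda_i,D_k)+c\sum_Cd_{l,C}.\]
The last sum is bounded independently of the chain, which proves the lower bound.

Finally the lower semicontinuous function $m_n$ attains its minimum on $[\Lambda_0,\Lambda_1]$. By Lemma \ref{key} the minimum point closest to $\Lambda_0$ is not interior. So $m_n(\Lambda)\geq\min_im_n(\Lambda_i)$ for all $n$, a contradiction.
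\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{criterion} there is $\kappa<1$ with $\Lambda(\alpha_i)\in\cS_\kappa$ for all $i$. Let $a=\sum a_i$. If $a>0$ then $\Lambda=a^{-1}\sum a_i\Lambda(\alpha_i)$ lies in $\cS_\kappa$ by Proposition \ref{convex}. If $a=0$ let $\Lambda\in\Omega$ be arbitrary. In both cases $\theta(\alpha)-a\wh\Lambda$ is nef. So $\Lambda(\alpha)\in\cS_\kappa$ by Proposition \ref{nef}, and $\alpha$ is cscK by Proposition \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Let $\Theta\subset\HH$ be the image. It is open by \cite{ls}, and it contains the K\"ahler classes of $\HH$ by the case $r=0$ of the theorem. A point on the geodesic between $\theta(\alpha_1)$ and $\theta(\alpha_2)$ has the form $\theta=a_1\theta(\alpha_1)+a_2\theta(\alpha_2)$ with $a_i\geq0$. The Hodge index theorem gives $a_1+a_2\leq1$. So
\[\alpha=\theta+K=2a_1\Lambda(\alpha_1)+2a_2\Lambda(\alpha_2)+(1-a_1-a_2)K\]
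is K\"ahler with $\theta(\alpha)=\theta$, and Theorem \ref{main} applies.

(ii) Assume that $\alpha$ is normalised, so that $K^2\leq\alpha^2$, and let $\alpha_t=\alpha+tK$. A direct computation gives
\[\theta(\alpha_t)=a\,\theta(\alpha)+\frac{t(1+t)K^2}{\alpha_t^2}\,K,\qquad a=\frac{\alpha^2+tK^2}{(1+2t)\alpha^2+t^2K^2}\leq1.\]
So $\alpha_t$ is cscK. (This also holds when $K^2=0$.) If $K$ is ample the whole segment $[\alpha,K]$ consists of cscK classes. The metrics vary smoothly along it, by uniqueness and the implicit function theorem \cite{ls}.

(iii) Let $\mathcal K$ be the sum of the nef cone and the convex hull of $\Theta\cup\{0\}$ in $H^{1,1}(X,\R)$. By Theorem \ref{main}, a K\"ahler class $\alpha$ is cscK if and only if $\theta(\alpha)\in\mathcal K$. Fix a K\"ahler class $\omega$. As $\Theta$ is open in $\HH$, any class near a point of $\Theta$ has the form $(1-s)\theta'$ or $\theta'+s\omega$, with $\theta'\in\Theta$ and $s\geq0$ small. So $\Theta$ lies in the interior of $\mathcal K$. This interior is an intersection of half-spaces $\{\theta:\theta\cdot\gamma>-c\}$. Since $\mathcal K$ contains the nef cone, each $\gamma$ is pseudoeffective and $c\geq0$. Substituting \eqref{theta} gives the stated inequalities.
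\end{proof}

\section{Two examples}
Let $Z=\{w=f=0\}\subset\PP^3$ be a cuspidal plane cubic. A general quintic $X=\{fq+wp=0\}$ containing $Z$ meets the plane $w=0$ in $Z$ and a smooth conic $\Gamma$ which avoids the cusp. It is smooth off $Z$ by Bertini's theorem. It is smooth along the plane because $p$ does not vanish at the singular points of $Z\cup\Gamma$. The class $K=Z+\Gamma$ is the hyperplane class, and
\[Z^2=-3,\quad\Gamma^2=-4,\quad Z\cdot\Gamma=6,\quad K\cdot Z=3,\quad K\cdot\Gamma=2.\]

We use the Noether--Lefschetz theorem of Brevik and Nollet \cite[Theorem 1.1]{bn}. For an integral curve $Z$ of embedding dimension two with $\mathcal I_Z(d-1)$ globally generated, $d\geq4$, it says that the class group of a very general surface of degree $d$ containing $Z$ is freely generated by $\cO(1)$ and $Z$. We take $X$ very general. Then $Z,\Gamma$ is a basis of $\operatorname{Pic}X$, and since both curves are negative they span the effective cone.

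\begin{lem}\label{divisors}
Let $\theta=\theta(L)$ with $L$ ample, and let $\Delta$ be an effective integral divisor on $X$ with $\Delta^2<0$. Then $\theta\cdot\Delta-\Delta^2\geq0$.
\end{lem}
\begin{proof}
By \eqref{theta} we have $\theta\cdot Z\geq-3$ and $\theta\cdot\Gamma\geq-2$. The nef classes $H_1=2Z+\Gamma$ and $H_2=Z+\frac32\Gamma$ are orthogonal to $Z$ and $\Gamma$ respectively, and have squares $8$ and $6$. As $\theta^2=5$, the Hodge index theorem gives $\theta\cdot H_1\geq6$ and $\theta\cdot H_2\geq5$. Write $\Delta\sim aZ+b\Gamma$ with integers $a,b\geq0$. One of $\Delta\cdot Z$ and $\Delta\cdot\Gamma$ is negative.

In the first case $\Delta\equiv bH_1+nZ$ with $n$ a positive integer. If $n\leq2b$ then $\theta\cdot\Delta\geq6b-3n\geq0$. Otherwise $\theta\cdot\Delta-\Delta^2\geq3n(n-1)-8b^2\geq0$.

In the second case $\Delta\equiv aH_2+\frac n2\Gamma$ with $n$ a positive integer. If $n\leq5a$ then $\theta\cdot\Delta\geq5a-n\geq0$. Otherwise $\theta\cdot\Delta-\Delta^2\geq n(n-1)-6a^2\geq0$.
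\end{proof}

We recall the definition from \cite{rt_diff}. For a nonempty proper closed subscheme with ideal $\mathcal I$, write $\chi(L^k\otimes\mathcal I^{kx})=a_0(x)k^2+a_1(x)k+o(k)$. Then $(X,L)$ is slope stable if
\begin{equation}\label{slope}
\int_0^c\Big(\mu(X,L)\,a_0(x)-a_1(x)-\frac{a_0'(x)}2\Big)dx>0
\end{equation}
for all such $\mathcal I$ and all $c>0$ up to and including the Seshadri constant. The condition is invariant under rescaling $L$.

\begin{prop}
Every polarisation of $X$ is slope stable.
\end{prop}
\begin{proof}
Replace $L$ by $\Lambda=\Lambda(L)$ and let $\theta=\theta(L)$. As in \cite{pr} we reduce to divisors. Choose a model with $\mathcal I\cdot\cO_Y=\cO_Y(-F)$, and write $F=\pi^*\Delta+F'$ with $\Delta$ effective on $X$ and $F'$ effective and exceptional. For $0\leq x\leq c$ the classes $P=\Lambda-xF$ and $Q=\pi_*P=\Lambda-x\Delta$ are nef.

We have $a_0=P^2/2$. The powers of $\mathcal I$ have finite colength in their integral closures, so Riemann--Roch on $Y$ gives $a_1\leq-K_Y\cdot P/2$. Since $\mu(X,\Lambda)=-1$, twice the integrand in \eqref{slope} is at least
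\[(K_Y+F)\cdot P-P^2\geq(K+\Delta)\cdot Q-Q^2-x^2F'^2.\]
The right hand side is positive for small $x>0$, as $\Delta$ and $F'$ are not both zero. So it suffices to show that $(K+\Delta)\cdot Q-Q^2\geq0$ for all $x\leq c$. If $\Delta^2\geq0$ this follows from Lemma \ref{cone}. If $\Delta^2<0$ it follows from Lemma \ref{divisors}, because
\[(K+\Delta)\cdot Q-Q^2=\Lambda\cdot\Delta+x(\theta\cdot\Delta-\Delta^2)-x^2\Delta^2.\qedhere\]
\end{proof}

Contracting $Z$ produces a singularity which is not log canonical. Odaka's theorem \cite{odaka} therefore suggests looking for instability where $Z$ has small area. The next result completes the proof of Theorem \ref{quintic}. It does not use Theorem \ref{ytd}.

\begin{prop}
The polarisation $L=801Z+401\Gamma$ is K-unstable.
\end{prop}
\begin{proof}
We have $L\cdot Z=3$ and $L\cdot\Gamma=3202$, so $L$ is ample. For $\Lambda=\Lambda(L)$,
\[\ell:=\Lambda\cdot Z=\frac{9615}{1286405}<\frac1{120}.\]
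Resolve the cusp to normal crossings by three blowups. The exceptional curves $E_1,E_2,E_3$ have squares $-3,-2,-1$, and $A(E_3)=5$. We have $\pi^*Z=\wt Z+2E_1+3E_2+6E_3$ and $\wt Z^2=-9$. The divisor
\[F=2\wt Z+6E_1+9E_2+18E_3\]
is orthogonal to $\wt Z,E_1,E_2$, and satisfies $F\cdot E_3=-1$ and $F^2=-18$. It is cut out by an ideal $\mathcal I$ on $X$, equal to $\mathcal I_Z^2$ away from the cusp $v^2=u^3$ and to $\mathcal I_Z^2\cdot(v^2,u^2v,u^3)$ near it. For $0\leq x\leq1/3$ the class $\Lambda-xF$ is an effective combination of $\wt Z$, $\Gamma$ and the $E_i$, and it is nonnegative on each of them. So it is nef.

Consider the degeneration to the normal cone of $\mathcal I$ with parameter $c=1/18$. It corresponds to the system $B_x=xF$, $0\leq x\leq c$, for which
\[h_1(\Lambda,xF)=(\ell+5x)+2x(2\ell-3)+18x^2=\ell(1+4x)-x+18x^2.\]
By \eqref{beta} its non-Archimedean Mabuchi invariant is a positive multiple of
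\[\int_0^{1/18}h_1(\Lambda,xF)\,dx=\frac1{18}\Big(\frac{10\ell}9-\frac1{108}\Big)<0.\]
After a sufficiently divisible base change and normalisation the central fibre is reduced, and the Donaldson--Futaki invariant is a positive multiple of this number \cite[\S7]{bhj}.
\end{proof}

Finally we show that the restriction to surfaces in Corollary \ref{cor}(ii) is necessary.

\begin{prop}
There is a smooth projective threefold $X$ with $K_X$ ample, a cscK class $\alpha$ and $t>0$ such that $\alpha+tK_X$ is not cscK.
\end{prop}
\begin{proof}
Let $M$ be the blowup of $\PP^2\times\PP^1$ at a point. Write $H_1,H_2$ for the hyperplane classes of the two factors and $E$ for the exceptional divisor. For small rational $\epsilon>0$ the classes
\[\chi=H_1+H_2-\epsilon E,\qquad\alpha=22H_1+H_2-2\epsilon E\]
are ample. For a subvariety $V$ of dimension $d>0$ and an ample class $L$ put
\[s_V(L)=d\,\frac{\chi\cdot L^{d-1}\cdot V}{L^d\cdot V}.\]

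As $\epsilon\to0$ we have $s_M(\alpha)\to12/11$. The limits of $s_V(\alpha)$ are $1/22$, $1/2$ or $1$ for the torus invariant curves, and $1/11$, $1$ or $23/22$ for the torus invariant surfaces. Every subvariety of $M$ is numerically an effective combination of invariant ones. So for small $\epsilon$ we have $s_V(\alpha)<s_M(\alpha)$ for all $V\subsetneq M$. For $L=\alpha+2\chi$, however, $s_E(L)=1/2$ while $s_M(L)\to5/12$. Fix $\epsilon$ so small that also $s_E(L)>s_M(L)$.

For $m$ large and divisible let $X\to M$ be the double cover branched along a smooth member of $|2(m\chi-K_M)|$. Omitting pullbacks, $K_X=m\chi$. The inequalities $s_V(\alpha)<s_X(\alpha)$ hold for all $V\subsetneq X$ by the projection formula. By \cite{gchen}, \cite{song} they imply that the $J$-equation for $(\alpha,K_X)$ is solvable. Then the Mabuchi energy is proper \cite{sw} and $\alpha$ is cscK \cite{cc}.

On the other hand take the polarisation $L=\alpha+\frac2mK_X$, the preimage of $E$, and a small $c>0$ independent of $m$. The threefold version of the integral \eqref{slope} equals
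\[\frac m6\int_0^c\Big(3\chi\cdot(L-xE)^2-s_M(L)\,(L-xE)^3\Big)dx+O(1)\]
as $m\to\infty$, with intersections computed on $M$. The integrand vanishes at $x=0$, where its derivative is $3(L^2\cdot E)(s_M(L)-s_E(L))<0$. So $(X,L)$ is slope unstable for large $m$, and $L$ is not cscK by \cite{rt_diff}.
\end{proof}

\end{document}
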